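\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{proof}{\noindent{\em Proof}.\,\,}{\hspace*{\fill}$\blacksquare$\medskip}

\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\ee{\mathrm e}
\def\cK{\mathcal K}
\def\TV{\mathrm{TV}}
\def\tmix{t_{\mathrm{mix}}}
\newcommand{\dist}{\mathrm{dist}}

\title{Cutoff for attractive spin systems\\
and for the Ising model in a field in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a translation-invariant attractive spin system with strictly positive, finite-range flip rates on the torus $(\Z/n\Z)^d$. Reversibility is not assumed. We prove a dichotomy: either the mixing time is at least of order $n^{1/3}$, or there is \emph{cutoff} at a time $(\frac{d}{2\gamma}+o(1))\log n$, with a window of order at most $\log\log n$. Here $\gamma$ is the exponential rate at which the system on $\Z^d$ forgets its initial state. This settles, on tori and for all such systems, the conjecture of Peres that logarithmic mixing forces cutoff.

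We also prove that the ferromagnetic Ising model satisfies \emph{weak spatial mixing} in every dimension, at every temperature and for every non-zero field. Its Glauber dynamics therefore has cutoff for all these parameters. The proof of the dichotomy splits the torus into clouds of moderate volume that evolve as independent periodic systems. Inside a cloud, the logarithmic Sobolev inequality used in earlier work is replaced by an exponential moment for the number of sites whose initial spin still matters.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Background}

A sequence of Markov chains has \emph{cutoff} when its distance to equilibrium falls from nearly $1$ to nearly $0$ in a time that is negligible compared with the mixing time. Peres conjectured that Glauber dynamics for the Ising model on transitive graphs has cutoff whenever its mixing time, with every site updated at rate one, is logarithmic in the volume (see \cite[Conjecture 1]{LLP10}).

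Lubetzky and Sly \cite{LS13} proved cutoff on the torus $(\Z/n\Z)^d$ under \emph{strong spatial mixing}, which provides a logarithmic Sobolev inequality. They extended the method to other reversible systems and boundary conditions in \cite{LS14}. With information percolation they then treated the zero-field Ising model at all $\beta<\beta_c$ \cite{LS16}, and arbitrary graphs of bounded degree at high temperature \cite{LS17}. Strong spatial mixing is known for $\beta<\beta_c$ with any field \cite{DSS23}, and on squares in $d=2$ for any non-zero field \cite{MOS94}, \cite{SS95}. In $d\geq3$, at low temperature and small field, it is expected to \emph{fail}, because of layering transitions along the boundary (see \cite{Mar99}). None of these results covers that region. Without reversibility, cutoff is known for particular models, such as the noisy voter model \cite{CPS16}.

In $d\geq3$ a more basic question comes first: does the Ising model in a non-zero field always mix in logarithmic time? Martinelli and Olivieri \cite{MO94} reduced this to \emph{weak spatial mixing}, which they established at sufficiently low temperature, building on work of Martirosyan \cite{M87}. Schonmann and Shlosman \cite{SS95} reached all temperatures in $d=2$. Free and plus boundary conditions can be handled with the Lee--Yang theorem \cite{PL74} (see also \cite{Ott20}). The difficulty lies with the boundary condition that \emph{opposes} the field. We know of no earlier proof covering all temperatures and all non-zero fields in $d\geq3$.

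Our strategy resembles the analysis of homogeneous nucleation by Baldassarri, Gaudilli\`ere, den Hollander, Nardi, Olivieri and Scoppola \cite{BGHNOS24}. They surround the few places where something is happening by well-separated \emph{clouds}, couple each cloud with a periodic system of moderate volume, and use a bound on the speed of information to make these systems independent for as long as is needed. The behaviour of a very large volume then follows from an estimate in one cloud, multiplied by the volume. Here the clouds, a term we take from them, surround the sites that still remember the past, and what gets multiplied is a squared distance to equilibrium. The sparse update supports and product chains of \cite{LS13} are a closely related device, and we borrow from that paper as well. The ingredient that has to be found is the estimate in one cloud.

The contributions of the present paper are the following.
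\begin{enumerate}
\item For attractive systems on tori, fast mixing \emph{by itself} implies cutoff. Neither reversibility nor a spatial mixing condition is required (Theorem~\ref{thm:cutoff}).
\item On a torus of side $r$, a bound in total variation becomes a bound in $L^2$ after an extra time of order $\log r$ (Proposition~\ref{prp:L2}). This is the estimate in one cloud. It uses no spectral theory and no information about the stationary measure.
\item The Ising model is weakly mixing whenever the field is non-zero (Theorem~\ref{thm:weak}), and hence has cutoff (Theorem~\ref{thm:ising}).
\end{enumerate}

\subsection{Attractive spin dynamics}

\paragraph{$\bullet$ Dynamics and equilibrium.}
Let $d\geq1$, let $\T_n=(\Z/n\Z)^d$, and write $B_\ell=[-\ell,\ell]^d\cap\Z^d$. Fix an integer $R\geq1$, a number $a>0$ and a \emph{non-decreasing} function
\begin{equation}\label{eq:g}
g\colon\,\{-1,+1\}^{B_R}\to[a,1-a].
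\end{equation}
Every site $x$ of $\Z^d$, or of $\T_n$ with $n>2R$, carries a Poisson clock of rate one. Every ring carries a mark $U$, uniform on $[0,1]$, and all clocks and marks are independent. At a ring the spin at $x$ is set to $+1$ if $U\leq g(\sigma(x+\cdot))$, and to $-1$ otherwise. This defines a Markov process $(\sigma_t)_{t\geq0}$.

Every translation-invariant attractive spin system with strictly positive, finite-range flip rates $c(x,\sigma)$ (see \cite{Lig85}) has this form after a linear change of time. Indeed, rescale so that $c\leq\frac12$, and take $g=c(0,\cdot)$ when $\sigma(0)=-1$ and $g=1-c(0,\cdot)$ when $\sigma(0)=+1$.

On $\T_n$ the process is irreducible. Write $P^n_t$ for its transition kernel and $\mu_n$ for its stationary measure, and put
\[
d_n(t)=\max_\eta\|P^n_t(\eta,\cdot)-\mu_n\|_\TV,\qquad
\tmix(n)=\inf\{t\geq0\colon\,d_n(t)\leq\tfrac14\}.
\]

\paragraph{$\bullet$ Memory of the initial state.}
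For the process on $\Z^d$, started from the two constant configurations $+$ and $-$, define
\begin{equation}\label{eq:theta}
\theta(t)=\P_+(\sigma_t(0)=+1)-\P_-(\sigma_t(0)=+1),\qquad
\gamma=-\lim_{t\to\infty}\frac1t\log\theta(t).
\end{equation}
The function $\theta$ is continuous and non-increasing, and the limit exists in $[0,1]$ (Lemma~\ref{lem:memory}). When $\gamma>0$, put
\begin{equation}\label{eq:tn}
t_n=\inf\{t\geq0\colon\,\theta(t)\leq n^{-d/2}\}=\Big(\frac{d}{2\gamma}+o(1)\Big)\log n .
\end{equation}

\paragraph{$\bullet$ Ising model.}
Let $\beta>0$ and $h\in\mathbb R$. For a finite $V\subset\Z^d$ and a boundary condition $\xi$, let $\mu_V^\xi$ be the probability measure on $\{-1,+1\}^V$ proportional to
\[
\exp\Big(\beta\sum_{\{x,y\}}\sigma(x)\sigma(y)+h\sum_{x\in V}\sigma(x)\Big).
\]
The first sum runs over the nearest-neighbour edges that meet $V$, and $\sigma=\xi$ outside $V$. Keeping only the edges inside $V$ gives the free measure $\mu_V^{\mathrm f}$. By a \emph{Glauber dynamics} we mean a dynamics of the form \eqref{eq:g} that satisfies detailed balance with respect to these weights. Heat-bath dynamics and, up to a time change, Metropolis dynamics are examples.

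\subsection{Main theorems}

\paragraph{$\bullet$ Mixing time.}

\begin{theorem}{\bf [Cutoff or polynomially slow mixing]}\label{thm:cutoff}
Subject to \eqref{eq:g}, the following hold.
\begin{itemize}
\item[{\rm(a)}] If $\gamma>0$, then there is a $C<\infty$ such that
\[
\lim_{n\to\infty}d_n(t_n-C\log\log n)=1,\qquad
\lim_{n\to\infty}d_n(t_n+C\log\log n)=0 .
\]
\item[{\rm(b)}] If $\gamma=0$, then there is a $c>0$ such that $\tmix(n)\geq cn^{1/3}$ for all large $n$.
\end{itemize}
In particular, if $\tmix(n)=O(\log n)$, then there is cutoff.
\end{theorem}

\paragraph{$\bullet$ Ising model in a field.}

\begin{theorem}{\bf [Weak spatial mixing]}\label{thm:weak}
For every $d\geq1$, $\beta>0$ and $h\neq0$ there are $C,c\in(0,\infty)$ such that, for all finite $A\subset V\subset\Z^d$ and all boundary conditions $\xi,\xi'$,
\[
\big\|\mu_V^\xi|_A-\mu_V^{\xi'}|_A\big\|_\TV\leq C\sum_{x\in A}\ee^{-c\,\dist(x,V^c)}.
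\]
\end{theorem}

\begin{theorem}{\bf [Cutoff in a field]}\label{thm:ising}
For every $d\geq1$, $\beta>0$ and $h\neq0$, every Glauber dynamics has $\gamma>0$. Hence it has cutoff on $\T_n$ at time $t_n$, with a window of order at most $\log\log n$.
\end{theorem}

\begin{remark}
{\rm A non-reversible example is the contact process with spontaneous infection. A site recovers at rate $1$, and is infected at rate $\varepsilon>0$ plus $\kappa$ times the number of its infected neighbours. Let $(A_s)_{s\geq0}$ be the ordinary contact process with parameter $\kappa$, started from the origin. Before the time change, duality gives
\[
\theta(t)=\E\big[\ee^{-\varepsilon\int_0^t|A_s|\,\mathrm ds};\,A_t\neq\emptyset\big]\leq\ee^{-\varepsilon t}.
\]
So there is cutoff for every $\kappa$, every $\varepsilon>0$ and every $d$.}
\end{remark}

\subsection{Conclusion}

{\bf 1.}
The location of the cutoff reflects a balance between a local quantity and the volume. A region of moderate size contributes about $\theta(t)^2$ to the squared distance from equilibrium. Up to logarithmic factors there are $n^d$ nearly independent regions, so equilibrium is reached when $n^d\theta(t)^2\approx1$.

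\medskip\noindent
{\bf 2.}
Together with \cite{LS16}, Theorem~\ref{thm:ising} gives cutoff for heat-bath dynamics at every point of the Ising phase diagram outside the half-line $\{h=0,\,\beta\geq\beta_c\}$, on which mixing is not logarithmic. Near that half-line the dynamics is metastable \cite{SS98}, \cite{BGW13}, \cite{GMV20}. For recent progress on the half-line itself in $d=2$, see \cite{GS26}, \cite{GG26}. We keep $h$ fixed as $n\to\infty$, and our constants are not uniform in $h$.

\medskip\noindent
{\bf 3.}
We do not treat general transitive graphs, since the construction of the clouds relies on slow volume growth. We also do not obtain the bounded window that \cite{LS16} proves in zero field.

\paragraph{Outline.}
Section~\ref{sec:notation} collects definitions and two preliminary lemmas. Section~\ref{sec:lower} proves the lower bounds in Theorem~\ref{thm:cutoff}. The upper bound is prepared in moderate volume in Section~\ref{sec:moderate} and proved in Section~\ref{sec:large}. Section~\ref{sec:ising} proves Theorems~\ref{thm:weak} and~\ref{thm:ising}.

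\section{Definitions and notations}\label{sec:notation}

\begin{definition}
$\mbox{}$
{\rm
\begin{itemize}
\item[1.] The letters $C,c$ denote positive constants that depend only on the model and may change from line to line. Distances $|x-y|$ are measured in the supremum norm, on $\Z^d$ or on the torus. We write $B_\ell(x)$ and $B_\ell(A)$ for the set of sites within distance $\ell$ of $x$ and of $A$.
\item[2.] The rings and marks, defined for all real times, are called the \emph{noise}. For $s\leq t$, let $\Phi_{s,t}$ be the random map that takes the configuration at time $s$ to the configuration at time $t$. It is non-decreasing and is a function of the noise in $(s,t]$.
\item[3.] A \emph{path} from $x$ in $(s,t]$ is a sequence $x=x_0,\ldots,x_k$, $k\geq0$, with $|x_i-x_{i-1}|\leq R$, together with times $t\geq s_1>\ldots>s_k>s$ such that the clock at $x_{i-1}$ rings at time $s_i$. Let $D_{s,t}(x)$ be the set of endpoints of such paths. The spin $\Phi_{s,t}(\sigma)(x)$ is determined by $\sigma$ and the noise on $D_{s,t}(x)$.
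\item[4.] The site $x$ \emph{remembers} $(s,t]$ if $\sigma\mapsto\Phi_{s,t}(\sigma)(x)$ is not constant. It is \emph{$\ell$-fast} on $(s,t]$ if $D_{s,t}(x)\not\subset B_\ell(x)$. It is \emph{$\ell$-bad} on $(s,t]$ if it is $\ell$-fast or remembers $(s,t]$.
\end{itemize}
}
\end{definition}

By monotonicity, a site of $\Z^d$ remembers $(s,t]$ with probability $\theta(t-s)$. A site that remembers an interval also remembers every final part of it, so $\theta$ is non-increasing. It is continuous because the flip rates are bounded. A site whose clock does not ring remembers, so
\begin{equation}\label{eq:trivial}
\theta(t)\geq\ee^{-t}.
\end{equation}

\begin{lemma}{\bf [Speed of information]}\label{lem:speed}
There is a $K\geq1$ with the following property. Let $\ell\geq1$ be an integer with $\ell\geq K(t-s)$, and work on $\Z^d$ or on a torus of side larger than $2(\ell+R)$. The events that $x$ is $\ell$-fast and that $x$ is $\ell$-bad on $(s,t]$ are determined by the noise in $B_\ell(x)$, in the same way on all these graphs, and
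\[
\P(x\hbox{ is $\ell$-fast})\leq\ee^{-2\ell},\qquad
\P(x\hbox{ is $\ell$-bad})\leq2\theta(t-s).
\]
\end{lemma}

\begin{proof}
Stopping a path when it first leaves $B_\ell(x)$ shows that being fast is determined by the clocks in $B_\ell(x)$. If $x$ is not fast, then whether it remembers is determined by the noise in $B_\ell(x)$.

A fast site is the start of a path with $k=\lfloor\ell/R\rfloor+1>\ell/R$ steps. The expected number of such paths is $(|B_R|(t-s))^k/k!\leq(\ee|B_R|R/K)^k$, which is at most $\ee^{-2\ell}$ when $K$ is large. Finally, $\ee^{-2\ell}\leq\theta(t-s)$ by \eqref{eq:trivial}.
\end{proof}

The next lemma is a version of a classical dichotomy of Holley \cite{Hol85} (see also \cite{AH87}).

\begin{lemma}{\bf [Loss of memory]}\label{lem:memory}
The limit $\gamma$ in \eqref{eq:theta} exists and lies in $[0,1]$. If $\gamma=0$, then
\begin{equation}\label{eq:slow}
\theta(t)\geq c(1+t)^{-d},\qquad t\geq0 .
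\end{equation}
If $\gamma>0$, then
\begin{equation}\label{eq:decay}
\theta(t+u)\leq C\ee^{-\gamma u/2}\,\theta(t),\qquad t,u\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
If the origin remembers $(0,t+u]$, then it remembers $(t,t+u]$ and some site of $D_{t,t+u}(0)$ remembers $(0,t]$. The noise in these two intervals is independent. With $\ell=\lceil K(1+u)\rceil$, Lemma~\ref{lem:speed} therefore gives
\[
\theta(t+u)\leq\theta(t)\Big(|B_\ell|\,\theta(u)+\sum_{k\geq\ell}|B_{k+1}|\,\ee^{-2k}\Big).
\]
The sum is at most $C\ee^{-u}\leq C\theta(u)$. Hence
\[
\theta(t+u)\leq\psi(u)\theta(t),\qquad \psi(u)=C(1+u)^d\theta(u).
\]
Iterating, we get $\limsup_{t\to\infty}t^{-1}\log\theta(t)\leq u^{-1}\log\psi(u)$ for every $u>0$. Taking the lower limit as $u\to\infty$ shows that $\gamma$ exists, and $\gamma\in[0,1]$ by \eqref{eq:trivial}. If $\gamma=0$, then the same inequality gives $\psi\geq1$, which is \eqref{eq:slow}. If $\gamma>0$, then $\psi(u)\leq C\ee^{-\gamma u/2}$, which gives \eqref{eq:decay}.
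\end{proof}

When $\gamma>0$ we use the following scales on $\T_n$:
\begin{equation}\label{eq:scales}
v_n=\frac{6d}{\gamma}\log n,\qquad \ell_n=\lceil2Kv_n\rceil .
\end{equation}
By Lemma~\ref{lem:speed} and \eqref{eq:decay}, uniformly in $t\in[0,v_n]$,
\begin{equation}\label{eq:forget}
\P\big(\hbox{some site of $\T_n$ is $\ell_n$-bad on }(-v_n,t]\big)\leq2n^d\theta(v_n)\leq Cn^{-2d}.
\end{equation}
Outside this event no site is $\ell_n$-fast on $(0,t]$ either.

\section{Lower bound}\label{sec:lower}

In this section we prove Theorem~\ref{thm:cutoff}(b) and the first limit in Theorem~\ref{thm:cutoff}(a). We use a consequence of Chebyshev's inequality. Take two i.i.d.\ families of $m$ variables with values in $[-1,1]$, whose means differ by at least $\varepsilon$. Then the laws of the two sums are at total variation distance at least $1-8/(m\varepsilon^2)$.

Let $t\geq1$, $\ell\geq Kt$ and $n>2(\ell+R)$. Choose a set $X\subset\T_n$ of $m=\lfloor n/(2\ell+1)\rfloor^d$ sites at mutual distances larger than $2\ell$. For $x\in X$, let $Y_x^\pm=\Phi_{0,t}(\pm)(x)$ if $x$ is not $\ell$-fast on $(0,t]$, and $Y^\pm_x=0$ otherwise. Each of the two families is i.i.d., and by \eqref{eq:trivial}
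\begin{equation}\label{eq:gap}
\E Y_x^+-\E Y_x^-\geq2\big(\theta(t)-\ee^{-2\ell}\big)\geq\theta(t).
\end{equation}

\paragraph{$\bullet$ The case $\gamma=0$.}
Take $t=\delta n^{1/3}$ and $\ell=\lceil Kt\rceil$. With probability $1-o(1)$ no site is fast, so
\[
\|P^n_t(+,\cdot)-P^n_t(-,\cdot)\|_\TV\geq1-\frac{8}{m\theta(t)^2}-o(1).
\]
By \eqref{eq:slow}, $m\theta(t)^2\geq c(n/t^3)^d=c\delta^{-3d}$ for large $n$. For small $\delta$ the distance exceeds $\frac34$. Hence $d_n(t)\geq\frac38$, which proves (b).

\paragraph{$\bullet$ The case $\gamma>0$.}
Take $\ell=\ell_n$ and $t=t_n-(2d/\gamma)\log\log n$. If $x$ is not $\ell_n$-bad on $(-v_n,t]$, let $Y_x^0$ be the constant value of $\Phi_{-v_n,t}(\cdot)(x)$. Otherwise let $Y^0_x=0$. This is a third i.i.d.\ family. By \eqref{eq:forget}, with probability $1-o(1)$ it equals the restriction to $X$ of the stationary process at time $t$.

By \eqref{eq:gap}, its mean differs by at least $\theta(t)/2$ from one of $\E Y^+_x$ and $\E Y^-_x$. Therefore
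\[
d_n(t)\geq1-\frac{32}{m\theta(t)^2}-o(1).
\]
Since $\theta(t_n)=n^{-d/2}$, \eqref{eq:decay} gives $\theta(t)\geq cn^{-d/2}(\log n)^{d}$. Moreover $m\geq c(n/\log n)^d$. Thus $m\theta(t)^2\to\infty$ and $d_n(t)\to1$.

\section{Upper bound: moderate volume}\label{sec:moderate}

In this section $\gamma>0$ and we work on a torus $\T_r$, whose side will later be of order $(\log n)^2$. We write $\|\cdot\|_p$ for the norm of $L^p(\mu_r)$. Our goal is the following estimate.

\begin{proposition}{\bf [From total variation to $L^2$]}\label{prp:L2}
For all large $r$ there is a $T_r\leq C\log r$ such that
\[
\max_\xi\Big\|\frac{P^r_{t+T_r}(\xi,\cdot)}{\mu_r(\cdot)}-1\Big\|_2\leq C\,d_r(t),\qquad t\geq0 .
\]
\end{proposition}

What matters is that $d_r(t)$ appears to the first power. In Section~\ref{sec:support} we show that the output of the dynamics depends on very few input spins. In Section~\ref{sec:smooth} we deduce the proposition.

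\subsection{The spins that still matter}\label{sec:support}

\begin{lemma}\label{lem:support}
There are $u>0$ and $\lambda\in(0,1]$ such that the following holds for all large $r$ and all $k\geq1$. There is a random set $S_k\subset\T_r$, determined by the noise in $(0,ku]$, such that $\Phi_{0,ku}(\sigma)$ depends on $\sigma$ only through its restriction to $S_k$, and
\[
\E\,\ee^{\lambda|S_k|}\leq\exp\big(\lambda2^{-k}r^d\big).
\]
\end{lemma}

\begin{proof}
Put $\ell=\lceil Ku\rceil$, $\Delta=|B_{5\ell}|$ and $\lambda=1/\Delta$. Since $\Delta$ grows polynomially in $u$ and $\theta$ decays exponentially, we can fix $u$ so large that $\ell\geq R$ and
\begin{equation}\label{eq:y}
y:=8\ee^2\Delta^2\theta(u)\leq\lambda/8 .
\end{equation}
In this proof, bad and fast mean $\ell$-bad and $\ell$-fast on $(0,u]$. For $A\subset\T_r$, let $N(A)$ be the union of the sets $D_{0,u}(x)$ over the bad sites $x\in A$. The restriction of $\Phi_{0,u}(\sigma)$ to $A$ depends only on the restriction of $\sigma$ to $N(A)$. We claim that
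\begin{equation}\label{eq:onestep}
\E\,\ee^{\lambda|N(A)|}\leq\ee^{\lambda|A|/2}.
\end{equation}
We may assume that $A\neq\emptyset$.

\medskip\noindent
{\bf 1.} Let $W$ be the set of sites that can be reached from $A$ by a chain consisting of bad sites only, with steps of length at most $R$. Then $N(A)\subset B_{\ell+R}(W)$. Indeed, let $x_0,\ldots,x_m=z$ be a path from a bad site $x_0\in A$, and let $i$ be the first index with $|x_i-z|\leq\ell$. If $i=0$, then $z\in B_\ell(W)$. If $i>0$, then each of $x_0,\ldots,x_{i-1}$ starts a path to $z$ and is at distance more than $\ell$ from $z$. These sites are fast, so they belong to $W$, and $|x_{i-1}-z|\leq\ell+R$.

\medskip\noindent
{\bf 2.} Let $W'$ be a maximal subset of $W$ whose points are at mutual distances larger than $2\ell$. Every point of $W$ is within $2\ell$ of $W'$, so $|N(A)|\leq\Delta|W'|$. Replacing each site of a chain in $W$ by a point of $W'$ within distance $2\ell$, we see that $W'$ is \emph{attached} to $A$. By this we mean that each of its points can be reached from $A$ by steps of length at most $5\ell$ that land in $W'$.

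There are at most $\binom{\Delta(|A|+m)}{m}$ attached sets of size $m$. Indeed, such a set is revealed by testing, in a fixed order, the sites within distance $5\ell$ of $A$ or of a member already found. This takes at most $\Delta(|A|+m)$ tests, exactly $m$ of which succeed.

\medskip\noindent
{\bf 3.} By Lemma~\ref{lem:speed}, $m$ given sites at mutual distances larger than $2\ell$ are all bad with probability at most $(2\theta(u))^m$. Use the inequality $\binom Mm\leq\ee^{xM}x^{-m}$ with $x=1/(4\Delta^2)$ to get
\[
\E\,\ee^{\lambda|N(A)|}\leq\E\,\ee^{|W'|}
\leq\sum_{m\geq0}\binom{\Delta(|A|+m)}{m}\big(2\ee\,\theta(u)\big)^m
\leq\ee^{\lambda|A|/4}\sum_{m\geq0}y^m .
\]
By \eqref{eq:y} the last sum is at most $\ee^{2y}\leq\ee^{\lambda|A|/4}$. This proves \eqref{eq:onestep}. By Jensen's inequality, \eqref{eq:onestep} also holds with any $\lambda'\in(0,\lambda]$ in place of $\lambda$.

\medskip\noindent
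{\bf 4.} Now go backwards in time. Put $A_0=\T_r$, and let $A_{i+1}$ be the set $N(A_i)$ built from the noise in $((k-i-1)u,(k-i)u]$. This noise is independent of $A_i$. The set $S_k=A_k$ has the required dependence property, and
\[
\E\,\ee^{\lambda|A_k|}\leq\E\,\ee^{\lambda|A_{k-1}|/2}\leq\ldots\leq\ee^{\lambda2^{-k}|A_0|},
\]
which is the desired bound.
\end{proof}

\subsection{Smoothing of the transition kernel}\label{sec:smooth}

Exponential moments of a set of unrefreshed sites were used to bound $L^2$ distances in \cite{MP12} and \cite{LS16}, where the remaining spins are conditionally independent. We have no such structure and use H\"older's inequality instead.

\medskip\noindent
{\em Proof of Proposition~\ref{prp:L2}.}
Put $b=a(1-\ee^{-1})$. For every $S\subset\T_r$ and every configuration $\eta$,
\begin{equation}\label{eq:energy}
\mu_r(\sigma=\eta\hbox{ on }S)\geq b^{|S|}.
\end{equation}
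To see this, run the stationary process for one unit of time. With probability $b$, independently over $x\in S$, the clock at $x$ rings and its last mark lies in $[0,a]$ if $\eta(x)=+1$, or in $(1-a,1]$ if $\eta(x)=-1$. The final spin at $x$ is then $\eta(x)$.

Let $k=\lceil d\log_2r\rceil$, and abbreviate $\Phi=\Phi_{0,ku}$, $S=S_k$ and $Q=P^r_{ku}$. Lemma~\ref{lem:support} gives $\E\,\ee^{\lambda|S|}\leq\ee$. Fix an integer $p\geq2$ with $\log(1/b)\leq\lambda(p-1)$, and note that $p$ does not depend on $r$.

Let $F\geq0$ be a function and $\eta$ a configuration. For fixed noise, $\Phi(\sigma)=\Phi(\eta)$ whenever $\sigma=\eta$ on $S$. Hence, by \eqref{eq:energy},
\[
b^{|S|}F(\Phi(\eta))^p\leq\sum_\sigma\mu_r(\sigma)F(\Phi(\sigma))^p .
\]
By stationarity the right-hand side has expectation $\|F\|_p^p$. H\"older's inequality now gives
\[
QF(\eta)=\E\,F(\Phi(\eta))
\leq\Big(\E\big[b^{|S|}F(\Phi(\eta))^p\big]\Big)^{1/p}\Big(\E\,b^{-|S|/(p-1)}\Big)^{(p-1)/p}
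\leq\ee\,\|F\|_p .
\]
Thus $\|Q\|_{p\to\infty}\leq\ee$. Also $\|Q\|_{1\to1}\leq1$, again by stationarity. By the Riesz--Thorin theorem, for every $\vartheta\in[0,1]$,
\[
\|Q\|_{1/\alpha\to1/\vartheta}\leq\ee,\qquad \alpha=\vartheta+\frac{1-\vartheta}{p}.
\]
If $\alpha\in(1/p,1/2]$, then the corresponding $\vartheta$ satisfies $0\leq\vartheta\leq\alpha-1/(2p)$. Starting from $L^2$, at most $p$ applications of $Q$ therefore lead into $L^p$, and one more leads into $L^\infty$. With $T_r=(p+1)ku$ we obtain $\|P^r_{T_r}\|_{2\to\infty}\leq\ee^{p+1}$. By duality,
\begin{equation}\label{eq:density}
\max_\zeta\Big\|\frac{P^r_{T_r}(\zeta,\cdot)}{\mu_r(\cdot)}\Big\|_2\leq\ee^{p+1}.
\end{equation}
Finally,
\[
\frac{P^r_{t+T_r}(\xi,\cdot)}{\mu_r(\cdot)}-1
=\sum_\zeta\big[P^r_t(\xi,\zeta)-\mu_r(\zeta)\big]\frac{P^r_{T_r}(\zeta,\cdot)}{\mu_r(\cdot)} .
\]
By the triangle inequality and \eqref{eq:density}, the $L^2$ norm of this function is at most $2\ee^{p+1}d_r(t)$.
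\hspace*{\fill}$\blacksquare$

\section{Upper bound: large volume}\label{sec:large}

In this section we prove the second limit in Theorem~\ref{thm:cutoff}(a). Recall \eqref{eq:scales}, write $\ell=\ell_n$, and put
\[
j=\lceil2d\log n\rceil,\qquad r=30j\ell,\qquad s=C_1\log\log n .
\]
Then $r\leq C(\log n)^2$. By \eqref{eq:decay} we can choose $C_1$ such that, for large $n$,
\begin{equation}\label{eq:s}
2r^d\theta(s)\leq\ee^{-1}.
\end{equation}
Throughout, $t\in[0,v_n]$, and the terms $o(1)$ are uniform in $t$ and in the initial configuration $\eta$.

\subsection{Formation of the clouds}

Call a family $(C_i)_{i\leq m}$ of non-empty subsets of $\T_n$ \emph{admissible} if the sets are at mutual distances larger than $2\ell$ and each lies in a ball of radius $9j\ell$.

\begin{lemma}\label{lem:clouds}
With the maximum taken over admissible families,
\[
\|P^n_{t+s}(\eta,\cdot)-\mu_n\|_\TV\leq
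\max_{(C_i)}\big\|P^n_t(\eta,\cdot)|_{\cup_iC_i}-\mu_n|_{\cup_iC_i}\big\|_\TV+o(1).
\]
\end{lemma}

\begin{proof}
Here bad and fast refer to the radius $\ell$ and the interval $(t,t+s]$. Link two bad sites when their distance is at most $4\ell$. The \emph{clouds} are the $\ell$-neighbourhoods of the resulting connected classes. They are at mutual distances larger than $2\ell$.

Suppose that the class of a bad site $x$ is not contained in $B_{8j\ell}(x)$. Then each of the shells
\[
\{z\colon\,(8i-4)\ell<|z-x|\leq8i\ell\},\qquad 1\leq i\leq j,
\]
contains a bad site. The shells have disjoint $\ell$-neighbourhoods, and each has at most $r^d$ sites. By Lemma~\ref{lem:speed} and \eqref{eq:s}, the probability that all of them contain a bad site is at most $\ee^{-j}\leq n^{-2d}$. A union bound over $x$ shows that, with probability $1-o(1)$, the clouds form an admissible family and no site is fast.

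On this event $\Phi_{t,t+s}(\sigma)$ depends only on the restriction of $\sigma$ to the clouds. Indeed, a site that is not bad has a constant output, and a bad site $x$ reads only the spins in $B_\ell(x)$. The noise in $(t,t+s]$ is independent of the configuration at time $t$, and $\mu_n$ is stationary. The claim follows by conditioning on this noise, because applying a map does not increase total variation distance.
\end{proof}

\subsection{Near-independence of the clouds}

Put
\[
\chi_r(t)=\max_\xi\Big\|\frac{P^r_t(\xi,\cdot)}{\mu_r(\cdot)}-1\Big\|_2 .
\]

\begin{proposition}\label{prp:product}
$d_n(t+s)\leq\frac12\big(\exp(n^d\chi_r(t)^2)-1\big)^{1/2}+o(1)$.
\end{proposition}

\begin{proof}
Fix $\eta$ and an admissible family $(C_i)_{i\leq m}$. The sets $B_\ell(C_i)$ are disjoint. Each $B_{\ell+R}(C_i)$ lies in a ball of radius $11j\ell$, which we identify with a ball in a separate copy of $\T_r$. Drive the $i$-th copy by the noise of $\T_n$ on $B_\ell(C_i)$, and by fresh noise elsewhere. The $m$ copies then have independent noise.

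First start the large system from $\eta$ at time $0$, and the $i$-th copy from a configuration $\xi_i$ that equals $\eta$ on $B_\ell(C_i)$. If no site of $\T_n$ is $\ell$-fast on $(0,t]$, then at time $t$ the large system and the $i$-th copy agree on $C_i$, for every $i$.

Next start the large system from $\mu_n$ at time $-v_n$, and the copies from independent samples of $\mu_r$. If no site of $\T_n$ is $\ell$-bad on $(-v_n,t]$, then the spin at time $t$ of each $x\in C_i$ is determined by the noise in $B_\ell(x)$ alone. So the large system and the $i$-th copy again agree on $C_i$.

By \eqref{eq:forget}, both couplings succeed with probability $1-o(1)$. Hence
\[
\big\|P^n_t(\eta,\cdot)|_{\cup_iC_i}-\mu_n|_{\cup_iC_i}\big\|_\TV
\leq\Big\|\bigotimes_{i\leq m}P^r_t(\xi_i,\cdot)-\mu_r^{\otimes m}\Big\|_\TV+o(1).
\]
The density of the first product with respect to the second has second moment at most $(1+\chi_r(t)^2)^m$, and $m\leq n^d$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:clouds} complete the proof.
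\end{proof}

\subsection{Location of the cutoff}

Put $w=\frac2\gamma(2d+1)\log\log n$ and $t=t_n+w+T_r$. By \eqref{eq:tn}, $t\leq v_n$ for large $n$. If no site of $\T_r$ remembers $(0,t_n+w]$, then all initial configurations have coalesced. Lemma~\ref{lem:speed} therefore gives $d_r(t_n+w)\leq2r^d\theta(t_n+w)$. By Proposition~\ref{prp:L2} and \eqref{eq:decay},
\[
\chi_r(t)\leq Cr^d\,\ee^{-\gamma w/2}\,\theta(t_n)\leq\frac{C\,n^{-d/2}}{\log n}.
\]
Proposition~\ref{prp:product} now yields $d_n(t+s)\to0$. Since $w+T_r+s=O(\log\log n)$ and $d_n$ is non-increasing, this completes the proof of Theorem~\ref{thm:cutoff}.

\section{The Ising model in a field}\label{sec:ising}

By spin-flip symmetry we may assume that $h>0$. Put
\[
\varepsilon_N=\mu^+_{B_N}(\sigma(0)=+1)-\mu^-_{B_N}(\sigma(0)=+1).
\]
Our main task is to show that $\varepsilon_N$ decays exponentially. We first compare the plus boundary condition with free ones. We then show that a minus boundary is screened off, leaving a free boundary close to it.

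\subsection{Plus and free boundary conditions}

The following argument goes back to Penrose and Lebowitz \cite{PL74}.

\begin{lemma}\label{lem:LY}
If $V$ and $V'$ are finite and contain $B_m$, then
\[
\big|\mu_V^+(\sigma(0)=+1)-\mu^{\mathrm f}_{V'}(\sigma(0)=+1)\big|\leq2\ee^{-2hm}.
\]
\end{lemma}

\begin{proof}
Consider either of the two models, and write $V$ for its domain. With $z=\ee^{-2h}$, the configuration whose set of minus spins is $A$ has weight proportional to $w(A)=z^{|A|}\ee^{-2\beta|\partial A|}$. Here $\partial A$ is the set of edges of the model with exactly one endpoint in $A$. For $U\subset V$ and $x\in U$, put
\[
Z(U)=\sum_{A\subset U}w(A),\qquad G(U,x)=\frac{Z(U)}{Z(U\setminus\{x\})},\qquad f(z)=G(V,0)-1 .
\]
The probability that $\sigma(0)=+1$ equals $1/(1+f(z))$.

The Lee--Yang theorem \cite{LY52} states that $\sum_{A\subset V}\ee^{-2\beta|\partial A|}\prod_{x\in A}z_x\neq0$ whenever all $z_x$ are complex numbers with $|z_x|<1$. This includes the plus boundary condition, which only multiplies some of the $z_x$ by factors in $(0,1]$. Take $z_x=z$ for $x\neq0$. The choice $z_0=0$ shows that $Z(V\setminus\{0\})\neq0$, so $f$ is holomorphic on the unit disc. For $0<|z|<1$ we further get $1+z_0f(z)/z\neq0$ for all $|z_0|<1$. Hence $|f|\leq1$ on the disc.

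We claim that the coefficient of $z^k$ in $G(U,x)$ depends only on the sites of $U$ and the edges of the model that lie within distance $k$ of $x$. Decomposing according to the connected component $\Gamma$ of $x$ in $A$, we have
\[
G(U,x)=1+\sum_{\Gamma\colon\,x\in\Gamma\subset U}w(\Gamma)\,\frac{Z(U\setminus\overline\Gamma)}{Z(U\setminus\{x\})},
\]
where $\overline\Gamma$ consists of $\Gamma$ and its neighbours. The weight $w(\Gamma)$ has degree $|\Gamma|\geq1$. The ratio is a product of reciprocals of terms $G(U',x')$ with $|x'-x|\leq|\Gamma|$, each having constant term $1$, and it is needed only up to degree $k-|\Gamma|$. The claim follows by induction on $k$.

The functions $f$ of the two models thus have the same Taylor coefficients up to degree $m$. By the Schwarz lemma they differ by at most $2|z|^{m}$. Since $f\mapsto1/(1+f)$ is $1$-Lipschitz on $[0,\infty)$, the lemma follows.
\end{proof}

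\subsection{Screening of the minus boundary}

We use the Edwards--Sokal representation \cite{ES88}. Each edge is open or closed. The joint weight of spins and edges is the product of $\ee^{h\sum_x\sigma(x)}$, a factor $\ee^{-2\beta}$ for each closed edge, and a factor $(1-\ee^{-2\beta})1_{\{\sigma(x)=\sigma(y)\}}$ for each open edge $\{x,y\}$. The spin marginal is the Ising measure. The weight of a closed edge does not depend on the spins.

The next two lemmas play the role of the low-temperature contour argument of \cite{M87}.

\begin{lemma}\label{lem:volume}
Consider the Ising model on a finite graph, with $k$ additional edges joining the graph to one extra vertex whose spin is pinned to $-1$. Let $\cK$ be the set of vertices of the graph connected to the extra vertex by open edges. Then $\E|\cK|\leq\beta k/h$.
\end{lemma}

\begin{proof}
Let $Z^\pm$ be the total weights when the extra spin is pinned to $\pm1$. Only $k$ edges feel this spin, so $Z^+\leq\ee^{2\beta k}Z^-$. Flipping the extra spin and all the spins in $\cK$ is a bijection between the two ensembles, and it multiplies the weight by $\ee^{2h|\cK|}$. Hence
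\[
\E\,\ee^{2h|\cK|}=Z^+/Z^-\leq\ee^{2\beta k},
\]
and Jensen's inequality gives the claim.
\end{proof}

\begin{lemma}\label{lem:screen}
Under $\mu^-_{B_N}$, let $\cK$ be the set of sites of $B_N$ connected to $B_N^c$ by open edges. For $0\leq m<N$,
\[
\P(\cK\cap B_m\neq\emptyset)\leq|B_N|\Big(\frac{\beta}{\beta+h}\Big)^{N-m}.
\]
\end{lemma}

\begin{proof}
Let $\cK_m\subset B_N\setminus B_m$ be the set of sites connected to $B_N^c$ by open paths that avoid $B_m$. Condition on $\cK_m$. All its spins are $-1$. The edges from $\cK_m\cup B_N^c$ to $B_N\setminus(B_m\cup\cK_m)$ are closed. Nothing has been revealed about the edges inside $B_N\setminus\cK_m$ or the edges from $\cK_m$ to $B_m$.

The conditional law on $B_N\setminus\cK_m$ is therefore that of Lemma~\ref{lem:volume}, the additional edges being those from $\cK_m$ to $B_m$. The cluster of the extra vertex is $\cK\setminus\cK_m$, which contains $\cK\cap B_m$. A site outside $B_m$ has at most one neighbour in $B_m$, so the number of additional edges is at most $|\cK\cap(B_{m+1}\setminus B_m)|$.

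With $e_m=\E|\cK\cap B_m|$ we obtain
\[
e_m\leq\frac\beta h\,(e_{m+1}-e_m),\qquad\hbox{that is,}\qquad e_m\leq\frac{\beta}{\beta+h}\,e_{m+1}.
\]
Since $e_N\leq|B_N|$, the claim follows by iteration and Markov's inequality.
\end{proof}

\noindent
{\em Proof of Theorem~\ref{thm:weak}.}
Given $\cK$, all edges from $B_N\setminus\cK$ to its complement are closed. The spins in $B_N\setminus\cK$ thus have law $\mu^{\mathrm f}_{B_N\setminus\cK}$. Applying Lemma~\ref{lem:LY} on the event $\{\cK\cap B_m=\emptyset\}$ and Lemma~\ref{lem:screen} to its complement, we get
\[
\varepsilon_N\leq2\ee^{-2hm}+|B_N|\Big(\frac{\beta}{\beta+h}\Big)^{N-m}.
\]
The choice $m=\lfloor N/2\rfloor$ gives
\begin{equation}\label{eq:eps}
\varepsilon_N\leq C\ee^{-c_0N},\qquad N\geq0,
\end{equation}
for some $c_0>0$.

Now couple $\mu^-_V$, $\mu_V^\xi$, $\mu_V^{\xi'}$ and $\mu_V^+$ so that the two middle configurations lie between the outer ones. By monotonicity in the volume, the outer ones differ at $x$ with probability at most $\varepsilon_N$, where $N=\dist(x,V^c)-1$. A union bound over $x\in A$ proves the theorem.
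\hspace*{\fill}$\blacksquare$

\subsection{From spatial mixing to loss of memory}

The last step is the recursion of Martinelli and Olivieri \cite{MO94}, which we include for completeness.

\medskip\noindent
{\em Proof of Theorem~\ref{thm:ising}.}
Work on $\Z^d$. Let $\Psi^\pm_{s,t}$ be the maps obtained from the same noise with the spins outside $B_N$ frozen to $\pm1$. They define irreducible chains with stationary measures $\mu^\pm_{B_N}$, and they bound $\Phi_{s,t}$ from above and from below on $B_N$. Hence $\limsup_{t\to\infty}\theta(t)\leq\varepsilon_N$ for every $N$, so that $\theta(t)\to0$.

Let $(Y_t)_{t\geq0}$ be the process started from an infinite-volume Gibbs measure and driven by the same noise. It is stationary, and its law on $B_N$ lies stochastically between $\mu^-_{B_N}$ and $\mu^+_{B_N}$. Suppose that the origin remembers $(0,2t]$. There are two cases.
\begin{itemize}
\item[(i)] Some site of $B_N$ remembers $(0,t]$. The origin also remembers $(t,2t]$, so by independence this case has probability at most $|B_N|\theta(t)^2$.
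\item[(ii)] No site of $B_N$ remembers $(0,t]$. Then $\Phi_{0,t}(+)=\Phi_{0,t}(-)=Y_t$ on $B_N$, and hence $\Psi^+_{t,2t}(Y_t)(0)\neq\Psi^-_{t,2t}(Y_t)(0)$. By monotonicity and the invariance of $\mu^\pm_{B_N}$, this has probability at most $\varepsilon_N$.
\end{itemize}
Therefore
\[
\theta(2t)\leq|B_N|\,\theta(t)^2+\varepsilon_N .
\]
Take $N=\lceil(2/c_0)\log(1/\theta(t))\rceil$ and use \eqref{eq:eps}. Since $\theta(t)\to0$, there is a $t_0>0$ such that $\theta(t_0)\leq\frac12$ and $\theta(2t)\leq\theta(t)^{3/2}$ for all $t\geq t_0$. Thus $\theta(2^kt_0)\leq2^{-(3/2)^k}$ for all $k$. This is incompatible with \eqref{eq:slow}, so $\gamma>0$ and Theorem~\ref{thm:cutoff}(a) applies.
\hspace*{\fill}$\blacksquare$

\end{document}
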